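\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\m}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}

\title[Gradient continuity up to the boundary]{Gradient H\"older continuity up to the boundary\\ for parabolic $p$-Laplace systems\\ with general Dirichlet data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B65, 35K40, 35K92, 35J47, 35B53}

\begin{document}

\begin{abstract}
We prove that the spatial gradient of a weak solution to the parabolic $p$-Laplace system is H\"older continuous up to the lateral boundary, for non-homogeneous Dirichlet data on $C^{1,\beta}$-domains. In every dimension $n\ge3$ the result covers the whole super-critical singular range $\frac{2n}{n+2}<p\le2$ and an explicit part of the degenerate range. For $n=3$ it includes $\frac65<p\le\frac{21}5$, and for $n=2$ every $p\ge\frac98$. For the elliptic system the admissible exponents contain the dimension-free interval $|p-2|\le1/\sqrt2$.
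\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We consider weak solutions $u\colon\Omega_T\to\R^N$, $N\ge1$, of the parabolic $p$-Laplace system
\begin{equation}\label{system}
 \partial_tu-\Div\A(Du)=b,\qquad \A(\xi):=\big(\mu^2+|\xi|^2\big)^{\frac{p-2}2}\xi,
\end{equation}
where $\Omega_T=\Omega\times(0,T)$, the set $\Omega\subset\R^n$ is bounded and open, $n\ge2$, and $\mu\in[0,1]$. On a portion of the lateral boundary $(\partial\Omega)_T$ the solution coincides with a given regular map $g$. Our aim is to show that $Du$ is H\"older continuous up to that portion, without assuming that $g$ vanishes or is small.

In the interior, this regularity is classical. It is due to Uhlenbeck \cite{U} for elliptic systems with $p\ge2$, see Acerbi \& Fusco \cite{AF} for $p<2$, and to DiBenedetto \& Friedman \cite{DF,DB} for parabolic systems. For a single equation, Lieberman \cite{L1,L2} extended it to the boundary.

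For systems, H\"older continuity of the gradient at the boundary was obtained for $g=0$ by Chen \& DiBenedetto \cite{CD} and, in the elliptic case, by Hamburger \cite{H}. The reason for this restriction is easy to see. If $u$ vanishes on a hyperplane, its odd reflection solves the same system. If $u$ equals a non-zero linear map $Ax$ there, then $u-Ax$ solves a system that has lost the Uhlenbeck structure. The case of general data is recorded as an open problem by B\"ogelein, Duzaar, Liao \& Scheven \cite{BDLS}, whose paper is our starting point, and again recently by Strunk \cite{St}.

Several weaker conclusions are available. Gradient bounds for general data were proved by Foss \cite{F} for minimizers and by B\"ogelein \cite{B} for parabolic systems. For zero data, gradient bounds persist in convex domains; see \cite{CM,BL,BDLS}. Partial regularity theory yields H\"older continuity of the gradient near almost every boundary point for classes of non-degenerate problems; see \cite{KM,BDM}. There are also results of perturbative type. Koshelev \cite{K} treats non-degenerate systems whose eigenvalues are globally close to each other, a condition that \eqref{system} violates whenever $p\ne2$. Beir\~ao da Veiga \& Crispo \cite{BC} obtain global $W^{2,q}$-estimates for zero data if $2-p\ge0$ is small in terms of the Calder\'on--Zygmund constant of the domain.

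\subsection{Statement of the results}
We write $Q_\varrho(z_o)=B_\varrho(x_o)\times(t_o-\varrho^2,t_o)$ for $z_o=(x_o,t_o)$. H\"older spaces on space-time sets refer to the parabolic metric. On the data we assume that, for some $\beta\in(0,1)$ and $\sigma>n+2$,
\begin{equation}\label{data}
 \partial\Omega\in C^{1,\beta},\quad g\in C^0(\overline{\Omega_T}),\quad Dg\in C^{0,\beta}(\overline{\Omega_T}),\quad \partial_tg,\,b\in L^\sigma(\Omega_T).
\end{equation}
The exponent is subject to two conditions. The first one concerns the stationary problem:
\begin{equation}\label{E}
 2n(n-2)(p-2)^2<(n+1)(n+2p-4).
\end{equation}
The second one concerns the time derivative:
\begin{equation}\label{P}
 \Big(1-\frac2p\Big)^2+\Big(1-\frac2{q_o}\Big)^2<1,\qquad\text{where } q_o:=n\max\Big\{1,\frac{4-p}p\Big\}.
\end{equation}

\begin{definition}
A map $u\in C^0([0,T];L^2(\Omega,\R^N))\cap L^p(0,T;W^{1,p}(\Omega,\R^N))$ is a weak solution of \eqref{system} if
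\[
 \iint_{\Omega_T}\big[-u\cdot\partial_t\varphi+\A(Du)\cdot D\varphi\big]\d x\d t=\iint_{\Omega_T}b\cdot\varphi\d x\d t
\]
for all $\varphi\in C_0^\infty(\Omega_T,\R^N)$. Boundary values are understood as traces.
\end{definition}

\begin{theorem}[Parabolic systems]\label{thm:main}
Let $p>\frac{2n}{n+2}$ satisfy \eqref{E} and \eqref{P}, and assume \eqref{data}. Let $u$ be a weak solution of \eqref{system} with
\[
 u=g\quad\text{on }(\partial\Omega)_T\cap Q_{2\varrho}(z_o),
\]
where $z_o\in(\partial\Omega)_T$ and $4\varrho^2<t_o$. Then
\[
 Du\in C^{0,\alpha}\big(\overline{\Omega_T\cap Q_\varrho(z_o)},\R^{Nn}\big)
\]
for some $\alpha=\alpha(n,N,p,\beta,\sigma)\in(0,1)$. The norm of $Du$ in this space is bounded in terms of $n,N,p,\beta,\sigma,\varrho,\Omega$ and of
\[
 \|Du\|_{L^p(\Omega_T\cap Q_{2\varrho}(z_o))}+\|Dg\|_{C^{0,\beta}}+\|b-\partial_tg\|_{L^\sigma},
\]
uniformly in $\mu\in[0,1]$.
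\end{theorem}

\begin{theorem}[Elliptic systems]\label{thm:ell}
Let $p>1$ satisfy \eqref{E}. Assume that $\partial\Omega$ and $g$ are of class $C^{1,\beta}$, and that $b\in L^\sigma(\Omega,\R^N)$ with $\sigma>n$. If $u\in W^{1,p}(\Omega,\R^N)$ solves $-\Div\A(Du)=b$ and $u=g$ on $\partial\Omega\cap B_{2\varrho}(x_o)$, then $u\in C^{1,\alpha}(\overline{\Omega\cap B_\varrho(x_o)},\R^N)$. The exponent and the bound for $Du$ have the same dependencies as in Theorem~\ref{thm:main}.
\end{theorem}

\begin{remark}[The range of exponents]
Condition \eqref{E} describes an interval, which contains $[2-\frac1{\sqrt2},2+\frac1{\sqrt2}]$ for every $n$. It holds for all $p>1$ if $n=2$, and for $1.11\le p\le4.23$ if $n=3$. In particular it holds whenever $\frac{2n}{n+2}<p\le2$.

The left-hand side of \eqref{P} decreases in $p\in(1,2]$. At $p=\frac{2n}{n+2}$ we have $q_o=n+4$, and \eqref{P} becomes $(n+4)^2<n^2(n+3)$, which is true for $n\ge3$. For $p\ge2$, condition \eqref{P} reads $\frac{p-2}p<\frac{2\sqrt{n-1}}n$. Thus Theorem~\ref{thm:main} applies, for any $N$, in the following cases:
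\[
\begin{array}{ll}
 n=2:&\frac98\le p<\infty,\\[3pt]
 n=3:&\frac65<p\le4.23,\\[3pt]
 4\le n\le7:\quad&\frac{2n}{n+2}<p\le3,\\[3pt]
 n\ge8:&\frac{2n}{n+2}<p\le2+\min\big\{\frac1{\sqrt2},\frac4{\sqrt n}\big\}.
\end{array}
\]
We do not claim that these ranges are optimal. Our method does not reach large $p$ in dimensions $n\ge3$, nor exponents very close to $1$ for the parabolic system in the plane.
\end{remark}

\subsection{Strategy of the proof}
The core of the paper is a Liouville theorem: a solution in $\R^n_+\times(-\infty,0)$ with bounded gradient and linear boundary values is linear. That boundary regularity hinges on such a property is familiar from the work of Giaquinta, Ne\v cas, John \& Star\'a \cite{GNJS} on non-degenerate elliptic systems. We treat the space and time variables by different arguments.

Section~\ref{sec:stat} deals with stationary solutions. We retain from the system only a pointwise inequality $|\Delta v|\le k|D^2v|$. Unlike the system, this inequality survives both the subtraction of a linear map and odd reflection. Condition \eqref{E} says precisely that $k$ is small enough for a weighted estimate of Cordes \cite{C}. Cordes-type conditions were used for interior $W^{2,2}$-estimates of $p$-harmonic functions by Manfredi \& Weitsman \cite{MW}.

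This argument does not carry over to the parabolic system, since the diffusivity $|Dv|^{p-2}$ need not be close to any constant. In Section~\ref{sec:time} we show instead that the solution does not depend on time. Differences in time vanish on the boundary, and the system they satisfy can be tested with their powers, in a range of exponents that is independent of the size of the diffusivity. This is $L^q$-dissipativity in the sense of Cialdea \& Maz'ya \cite{CiM}. We alternate these energy estimates with an interpolation that uses the boundedness of the flux $\A(Dv)$ and needs no non-degeneracy. Under \eqref{P} we reach an estimate that is stronger than scaling permits, unless $\partial_tv=0$. The idea of reducing a parabolic problem to an elliptic one through higher integrability of the time derivative is due to Ne\v cas \& \v Sver\'ak \cite{NS}.

In Section~\ref{sec:model} we convert the Liouville theorem into an estimate for linear data on a flat boundary. Here we use a version of DiBenedetto's alternative on intrinsic cylinders. The theorems follow in Section~\ref{sec:proof} by comparison.

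\section{Preliminaries}

\subsection{Notation and intrinsic scaling}
A superscript $+$ denotes the intersection with $\{x_n>0\}$, and the center of a ball or cylinder is omitted if it is the origin. We often suppress $\mathrm dx\d t$, and $\fint$ denotes a mean value. For $\lambda>0$ we let
\[
 Q_{r,\lambda}(z_o):=B_r(x_o)\times(t_o-\lambda^{2-p}r^2,t_o),\qquad
 v_{r,\lambda}(x,t):=\frac{v(rx,\lambda^{2-p}r^2t)}{\lambda r}.
\]
If $v$ solves
\begin{equation}\label{hom}
 \partial_tv-\Div\A(Dv)=0
\end{equation}
in $Q_{r,\lambda}$, then $v_{r,\lambda}$ solves it in $Q_1$, with $\mu/\lambda$ in place of $\mu$. If $p>\frac{2n}{n+2}$ and $R>0$, the choice $r=R\min\{1,\lambda^{\frac{p-2}2}\}$ for $\lambda\ge1$ gives
\begin{equation}\label{start}
 Q_{r,\lambda}\subset Q_R,\qquad \lambda^p|Q_{r,\lambda}|\to\infty\quad\text{as }\lambda\to\infty.
\end{equation}
Hence a bound for $\iint_{Q_R}|Dv|^p$ implies $\fint_{Q_{r,\lambda}}|Dv|^p\le\lambda^p$ for all large $\lambda$. The same holds for cylinders intersected with a half-space whose closure contains the center.

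\subsection{Properties of the vector field $\A$}
For $\xi\ne\eta$ we have $\A(\xi)-\A(\eta)=\mathbb M(\xi-\eta)$, where $\mathbb M=\int_0^1D\A(\eta+s(\xi-\eta))\d s$. This matrix is symmetric, and its eigenvalues lie between $\m$ and $(p-1)\m$, with
\begin{equation}\label{def:m}
 \m=\m(\xi,\eta):=\int_0^1\big(\mu^2+|\eta+s(\xi-\eta)|^2\big)^{\frac{p-2}2}\d s\approx(\mu+|\xi|+|\eta|)^{p-2}.
\end{equation}
The implicit constants depend only on $p$; cf.\ \cite{AF}. Products containing $\m|\xi-\eta|$ are set equal to zero if $\xi=\eta$.

\begin{lemma}\label{lem:angle}
Suppose that $q\ge2$ satisfies
\begin{equation}\label{adm}
 \Big(1-\frac2p\Big)^2+\Big(1-\frac2q\Big)^2<1.
\end{equation}
Then there is $c=c(p,q)>0$ such that for every orthogonal projection $\Pi$ of $\R^{Nn}$,
\[
 \big(\A(\xi)-\A(\eta)\big)\cdot\big(I+(q-2)\Pi\big)(\xi-\eta)\ge c\,\m|\xi-\eta|^2.
\]
\end{lemma}

\begin{proof}
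If a symmetric matrix $S$ has its eigenvalues in $[s_1,s_2]\subset(0,\infty)$, then $|S\zeta-\frac{s_1+s_2}2\zeta|\le\frac{s_2-s_1}2|\zeta|$. Therefore the angle between $\zeta$ and $S\zeta$ is at most $\arcsin\frac{s_2-s_1}{s_2+s_1}$. We apply this to $\mathbb M$ and to $I+(q-2)\Pi$. The two vectors in the claim then enclose an angle of at most $\arcsin|1-\frac2p|+\arcsin(1-\frac2q)$, which is less than $\frac\pi2$ by \eqref{adm}.
\end{proof}

\subsection{Interior regularity}
The following is contained in \cite[Ch.~VIII, Theorems 5.1 and 5.2$'$; Ch.~IX, Theorem 1.1]{DB}. For a treatment that includes the parameter $\mu$, see \cite{BDLS2}.

\begin{theorem}\label{thm:int}
Let $p>\frac{2n}{n+2}$ and $\mu\in[0,1]$. There is $\alpha_o=\alpha_o(n,N,p)>0$ such that every weak solution of \eqref{hom} in $Q_1$ with $\iint_{Q_1}|Dv|^p\le M$ satisfies $\|Dv\|_{C^{0,\alpha_o}(Q_{1/2})}\le C(n,N,p,M)$.
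\end{theorem}

\subsection{The inequality of Cordes}
Let $K_n:=\frac{2n-1}{n+1}$. The next two lemmata are essentially due to Cordes \cite{C}. We prove them because we need the exact constant, and a version for vector-valued maps that are only known to be of class $W^{2,2}$.

\begin{lemma}\label{lem:weight}
For every $K>K_n$ there is $\gamma\in(n-2,n)$ such that
\[
 \int_{\R^n}\frac{|D^2\varphi|^2}{\eps+|x|^\gamma}\d x\le K\int_{\R^n}\frac{|\Delta\varphi|^2}{\eps+|x|^\gamma}\d x
\]
for all $\eps>0$ and all $\varphi\in W^{2,2}(\R^n,\R^N)$.
\end{lemma}

\begin{proof}
It suffices to consider $N=1$. The singular integral operator $\mathcal T=D^2\Delta^{-1}$ is an isometry on $L^2$. We first show that its norm on $L^2(|x|^{2-n}\mathrm dx)$ is at most $\sqrt{K_n}$. For $n=2$ there is nothing to prove. Let $n\ge3$, and let $\varphi$ be the Newtonian potential of a function in $C_0^\infty(\R^n)$. From
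\[
 |D^2\varphi|^2-|\Delta\varphi|^2=\Div\big(\tfrac12D|D\varphi|^2-\Delta\varphi\,D\varphi\big)
\]
we obtain, with $r=|x|$,
\begin{equation}\label{reilly}
 \int\frac{|D^2\varphi|^2-|\Delta\varphi|^2}{r^{n-2}}\d x=(n-2)\Big[J(\varphi)-\tfrac12|S^{n-1}||D\varphi(0)|^2\Big],
\end{equation}
where $J(\varphi):=-\int r^{1-n}\partial_r\varphi\,\Delta\varphi\d x$. We expand $\varphi$ in orthonormal spherical harmonics. The form $J$ is diagonal with respect to this expansion.

The radial part $\varphi_o$ contributes $-(n-1)\int r^{-n}|\partial_r\varphi_o|^2\d x\le0$. We write a term of degree $l\ge1$ as $rV(\log r)Y(x/r)$. Its Laplacian is $r^{-1}F(\log r)Y(x/r)$, where
\[
 F=V''+nV'-\Lambda V,\qquad\Lambda=(l-1)(l+n-1).
\]
It contributes $\int_\R F^2$ to $\int r^{2-n}|\Delta\varphi|^2\d x$, and
\[
 -\int_\R(V+V')F=\Lambda\int_\R V^2-(n-1)\int_\R|V'|^2+\tfrac n2V(-\infty)^2
\]
to $J(\varphi)$. For $l=1$ the first term on the right is absent, and the last terms add up to $\frac12|S^{n-1}||D\varphi(0)|^2$. For $l\ge2$ we have $V(-\infty)=0$ and $\Lambda\ge n+1$. Moreover $\int F^2\ge\Lambda^2\int V^2$ by Plancherel's theorem. Hence the right-hand side of \eqref{reilly} is at most $\frac{n-2}{n+1}\int r^{2-n}|\Delta\varphi|^2\d x$. This proves the bound, since $1+\frac{n-2}{n+1}=K_n$.

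The operator $\mathcal T$ is also bounded on $L^2(|x|^{1-n}\mathrm dx)$; see \cite{S}. By interpolation with change of measure \cite{SW}, its norm on $L^2(|x|^{-\gamma}\mathrm dx)$ is at most $\sqrt K$ for some $\gamma\in(n-2,n-1)$. Finally, we use the pointwise identity
\[
 \frac{|f|^2}{\eps+|x|^\gamma}=\min_{f=f_0+f_1}\Big[\frac{|f_0|^2}\eps+\frac{|f_1|^2}{|x|^\gamma}\Big].
\]
We take the optimal splitting of $f=\Delta\varphi$ and use $\mathcal Tf_0+\mathcal Tf_1$ as a splitting of $D^2\varphi$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:cordes}
Let $k^2K_n<1$. If $w\in W^{2,2}_{\rm loc}(B_1,\R^N)$ satisfies $|\Delta w|\le k|D^2w|$ a.e., then
\[
 \|Dw\|_{C^{0,\alpha}(B_{1/2})}\le C\|Dw\|_{L^1(B_1)},
\]
where $\alpha>0$ and $C$ depend only on $n$ and $k$.
\end{lemma}

\begin{proof}
Choose $K>K_n$ with $k^2K<1$, and the corresponding $\gamma$. Let $B_R(y)\Subset B_1$, and let $\zeta\in C_0^\infty(B_R(y))$ be a standard cut-off function that equals $1$ on $B_{R/2}(y)$. We may assume that $w$ has mean value zero on $B_R(y)$. Then $\varphi=\zeta w$ satisfies
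\[
 |\Delta\varphi|\le k|D^2\varphi|+C\big(R^{-1}|Dw|+R^{-2}|w|\big)\chi_{B_R(y)\setminus B_{R/2}(y)}.
\]
We apply Lemma~\ref{lem:weight} with center $y$ and absorb the term with $D^2\varphi$, which is finite. Letting $\eps\downarrow0$ and using Poincar\'e's inequality, we find
\[
 \int_{B_r(y)}|D^2w|^2\le C\Big(\frac rR\Big)^\gamma R^{-2}\int_{B_R(y)}|Dw|^2\qquad\text{for }r\le\tfrac R2.
\]
Morrey's lemma gives, with $2\alpha=\gamma-n+2$,
\[
 \sup_{B_{R/2}(y)}|Dw|+R^\alpha[Dw]_{\alpha,B_{R/2}(y)}\le C\Big(\fint_{B_R(y)}|Dw|^2\Big)^{\frac12}.
\]
Since this holds on every such ball, the usual interpolation and absorption argument lowers the exponent on the right-hand side to $1$.
\end{proof}

\section{Stationary solutions with linear boundary values}\label{sec:stat}
Throughout the rest of the paper, $A\in\R^{Nn}$ denotes a matrix with $Ae_n=0$. We define $k\ge0$ by
\[
 k^2:=\frac{(n-1)(p-2)^2}{(p-1)^2+n-1}.
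\]
Then \eqref{E} is equivalent to $k^2K_n<1$. For $n\ge3$ it also implies $p\le n+2$.

\subsection{A pointwise inequality}
\begin{lemma}\label{lem:kato}
Let $1<p\le n+2$, and let $\iota$ lie between $0$ and $p-2$. Suppose that $E\in\R^{Nn}$ with $|E|=1$ and a symmetric array $D^2v=(v^i_{\alpha\beta})$ satisfy
\[
 \Delta v+\iota Ed=0,\qquad\text{where } d_\beta:=\sum_{i,\alpha}E^i_\alpha v^i_{\alpha\beta}.
\]
Then $|\Delta v|\le k|D^2v|$.
\end{lemma}

\begin{proof}
We may assume $\Delta v\ne0$. Put $\nu=d/|d|$ and $e=|E\nu|\in(0,1]$, so that $|\Delta v|=|\iota|e|d|$. Let $H^i$ and $T^i$ be the trace-free parts of $D^2v^i$ and of $\frac12(E^i\otimes\nu+\nu\otimes E^i)$. Then
\[
 \sum_iT^i\cdot H^i=|d|-\tfrac1nE\nu\cdot\Delta v=|d|\Big(1+\frac{\iota e^2}n\Big),
\]
and
\[
 \sum_i|T^i|^2=\frac{1+e^2}2-\frac{e^2}n\le\frac{n-1}n.
\]
Since $-1<\iota\le n$, we have
\[
 1+\frac{\iota e^2}n-e\Big(1+\frac\iota n\Big)=(1-e)\Big(1-\frac{\iota e}n\Big)\ge0.
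\]
The Cauchy--Schwarz inequality therefore gives
\[
 |D^2v|^2=\frac{|\Delta v|^2}n+\sum_i|H^i|^2\ge\Big[\frac1n+\frac{(n+\iota)^2}{n(n-1)\iota^2}\Big]|\Delta v|^2.
\]
The bracket is smallest for $\iota=p-2$, where it equals $k^{-2}$.
\end{proof}

\subsection{The boundary estimate}
\begin{proposition}\label{prop:stat}
Let $1<p\le n+2$ satisfy \eqref{E}. If $v\in W^{1,p}(B_2^+,\R^N)$ solves $\Div\A(Dv)=0$ and $v=Ax$ on $B_2\cap\{x_n=0\}$, then
\[
 \|Dv-A\|_{C^{0,\alpha}(B_{1/2}^+)}\le C\|Dv-A\|_{L^1(B_1^+)},
\]
where $\alpha>0$ and $C$ depend only on $n$ and $p$.
\end{proposition}

\begin{proof}
For $\eps\in(0,1)$ we let
\[
 \mathbf a_\eps(s):=\Big(\frac{\eps+\mu^2+s^2}{1+\eps(\mu^2+s^2)}\Big)^{\frac{p-2}2},\qquad F_\eps(\xi):=\int_0^{|\xi|}s\,\mathbf a_\eps(s)\d s.
\]
The function $\iota_\eps(s):=s\mathbf a_\eps'(s)/\mathbf a_\eps(s)$ takes its values between $0$ and $p-2$. Each $F_\eps$ is smooth and uniformly convex, and has bounded second derivatives. Moreover $F_\eps(\xi)\ge c|\xi|^{\min\{p,2\}}-C$ uniformly in $\eps$, and $F_\eps\to F_0$ locally uniformly, where $DF_0=\A$.

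By mollifying the odd extension of $v-Ax$, we obtain smooth maps $g_j\to v$ in $W^{1,p}(B_1^+)$ with $g_j=Ax$ on $\{x_n=0\}$. We choose $\eps_j\downarrow0$ such that $\int_{B_1^+}F_{\eps_j}(Dg_j)\to\int_{B_1^+}F_0(Dv)$. Let $v_j$ minimize $\int_{B_1^+}F_{\eps_j}(D\,\cdot\,)$ with boundary values $g_j$. By lower semicontinuity, any weak limit of $(v_j)$ in $W^{1,\min\{p,2\}}$ has $F_0$-energy at most that of $v$. It also has the same trace as $v$. By strict convexity it equals $v$.

The difference quotient method shows that $v_j\in W^{2,2}(B_r^+)$ for $r<1$. Almost everywhere on $\{Dv_j\ne0\}$, the Euler--Lagrange system has the form considered in Lemma~\ref{lem:kato}, with $E=Dv_j/|Dv_j|$ and $\iota=\iota_{\eps_j}(|Dv_j|)$. On $\{Dv_j=0\}$ we have $D^2v_j=0$ a.e. Hence $|\Delta v_j|\le k|D^2v_j|$ a.e.

The odd extension $w_j$ of $v_j-Ax$ belongs to $W^{2,2}_{\rm loc}(B_1)$ and satisfies the same inequality. By Lemma~\ref{lem:cordes}, the gradients $Dw_j$ converge locally uniformly in $B_1$. They are bounded in $L^{\min\{p,2\}}(B_1)$, so they also converge in $L^1(B_1)$. The estimate of Lemma~\ref{lem:cordes} thus passes to the limit.
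\end{proof}

\begin{lemma}\label{lem:liou-stat}
Let $p>1$ satisfy \eqref{E}. Every Lipschitz solution of $\Div\A(Dv)=0$ in $\R^n_+$ with $v=Ax$ on $\{x_n=0\}$ is linear.
\end{lemma}

\begin{proof}
If $p\le n+2$, we apply Proposition~\ref{prop:stat} to $v(Rx)/R$. This gives $[Dv]_{\alpha,B_{R/2}^+}\le CR^{-\alpha}$, and we let $R\to\infty$.

Otherwise $n=2$ and $p>4$. For $h\in\R$, the map $w=v(\cdot+he_1)-v-hAe_1$ is bounded and vanishes on the boundary. The coefficient $\m=\m(Dv(\cdot+he_1),Dv)$ is bounded as well. Testing the difference of the two systems with $\zeta^2w$ yields
\[
 \int_{\R^2_+}\m|Dw|^2\zeta^2\le C\int_{\R^2}|D\zeta|^2.
\]
A sequence of logarithmic cut-off functions shows that $w=0$. Hence $v=Ax+\phi(x_2)$, and the system says that $\A(A+\phi'\otimes e_2)e_2$ is constant. By strict monotonicity, $\phi'$ is constant.
\end{proof}

\section{A Liouville theorem for ancient solutions}\label{sec:time}

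\begin{theorem}\label{thm:liou}
Let $p>1$ satisfy \eqref{P}. Let $v$ be a local weak solution of \eqref{hom} in $\R^n_+\times(-\infty,0)$ with $Dv\in L^\infty$ and $v=Ax$ on $\{x_n=0\}$. Then $v$ does not depend on $t$. If \eqref{E} holds as well, then $v$ is linear.
\end{theorem}

The second assertion follows from the first one and Lemma~\ref{lem:liou-stat}. After passing to $v_{1,\lambda}$ we may assume that
\begin{equation}\label{bounded}
 \mu+|Dv|\le1,\qquad\text{and hence}\qquad|\A(Dv)|\le1.
\end{equation}
The constants in this section are uniform over all solutions as in the theorem that satisfy \eqref{bounded}. They may depend on $n,N,p$, on the exponents $q$, and on the radius $R\ge1$ of the cylinder considered. The class of these solutions is invariant under $v\mapsto v_{L,1}$ for every $L>0$.

We let $\zeta$ be a smooth cut-off function that equals $1$ on $Q_R$ and vanishes near the parabolic boundary of $Q_{2R}$. Test functions that are not differentiable in time are justified by Steklov averaging.

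\subsection{The time derivative}
\begin{lemma}\label{lem:vt}
We have $\iint_{Q_R^+}|\partial_tv|^2\le C$.
\end{lemma}

\begin{proof}
Given $x$ and two times $s,t$, we test the system with a bump function on a ball in $\R^n_+$ whose radius and distance to $x$ are comparable to $|t-s|^{1/2}$. By \eqref{bounded} this gives
\begin{equation}\label{half}
 |v(x,t)-v(x,s)|\le C|t-s|^{\frac12}.
\end{equation}
For $h>0$ let $[f]_h(t):=\int_0^\infty e^{-s}f(t-hs)\d s$, so that $\partial_t[f]_h=(f-[f]_h)/h$. The map $\zeta^2\partial_t[v]_h$ vanishes on $\{x_n=0\}$, and we use it as a test function. We split $v=[v]_h+(v-[v]_h)$ in the time term and discard a non-negative integral at $t=0$. The time term is then at least
\[
 \iint\zeta^2|\partial_t[v]_h|^2-\frac1{2h}\iint|\partial_t\zeta^2|\,|v-[v]_h|^2\ge\iint\zeta^2|\partial_t[v]_h|^2-C,
\]
where we used \eqref{half}. Recall that $\A=DF_0$ with $F_0\ge0$ convex. Convexity and Jensen's inequality give
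\[
 \A(Dv)\cdot D\partial_t[v]_h\ge\frac{F_0(Dv)-F_0([Dv]_h)}h\ge\partial_t[F_0(Dv)]_h.
\]
The integral of the last expression against $\zeta^2$ is at least $-C$. Altogether,
\[
 \iint\zeta^2|\partial_t[v]_h|^2\le C+C\iint\zeta|D\zeta|\,|\partial_t[v]_h|.
\]
We apply Young's inequality and let $h\downarrow0$.
\end{proof}

\subsection{Energy estimates for differences in time}
For $h\in(0,1]$ we set
\[
 w(x,t):=v(x,t)-v(x,t-h),\qquad\m:=\m\big(Dv(x,t),Dv(x,t-h)\big).
\]
Then $w=0$ on $\{x_n=0\}$, and $|w|+|Dw|\le C$. By \eqref{P} we can fix $q_1>q_o$ such that \eqref{adm} holds for all $q\in[2,q_1]$. Let $\theta:=(2-p)_+$.

\begin{lemma}\label{lem:cacc-q}
For $2\le q\le q_1$ we have
\[
 \iint_{Q_R^+}\m|w|^{q-2}|Dw|^2\le C\iint_{Q_{2R}^+}|w|^{q-\theta}.
\]
\end{lemma}

\begin{proof}
We test the difference of the systems at the times $t$ and $t-h$ with $\zeta^2|w|^{q-2}w$. Observe that
\[
 D\big(|w|^{q-2}w\big)=|w|^{q-2}\big(I+(q-2)\Pi\big)Dw,
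\]
where $\Pi$ projects every column of a matrix onto the span of $w$. Lemma~\ref{lem:angle} gives
\[
 \iint\m|w|^{q-2}|Dw|^2\zeta^2\le C\iint_{Q_{2R}^+}\Big[\m|Dw||w|^{q-1}\zeta+|w|^q\Big].
\]
If $p\ge2$, then $\m\le C$ and Young's inequality yields the claim.

If $p<2$, then \eqref{def:m} implies $\m|Dw|\le C|Dw|^{p-1}$. Hence $(\m|Dw|)^{p'}\le C\m|Dw|^2$, where $p'=\frac p{p-1}>2$. Young's inequality with exponents $p'$ and $p$ now gives
\[
 \m|Dw||w|^{q-1}\zeta\le\eps\,\m|w|^{q-2}|Dw|^2\zeta^2+C_\eps|w|^{q-2+p}.
\]
We absorb the first term and use $|w|^q\le C|w|^{q-\theta}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:liou} in the case $p\ge2$}
We claim that, for every $R\ge1$,
\begin{equation}\label{vt-q}
 \iint_{Q_R^+}|\partial_tv|^q\le C\qquad\text{for }2\le q\le q_1+2.
\end{equation}
By Lemma~\ref{lem:vt} and H\"older's inequality, it suffices to pass from an exponent $q\in[2,q_1]$ to $q+2$. Assume \eqref{vt-q} for such a $q$, and put $W=w/h$. Lemma~\ref{lem:cacc-q} shows that
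\[
 \iint_{Q_{2R}^+}\Big[\m|W|^{q-2}|DW|^2+|W|^q\Big]\le C
\]
independently of $h$. For $M>0$ let $S=\min\{|W|,M\}$. We test the undifferentiated system with $\zeta^2S^qW$. By \eqref{def:m} and \eqref{bounded} we have $|\A(Dv)|\le C\sqrt\m$. Therefore
\begin{align*}
 \iint\zeta^2S^qW\cdot\partial_tv
 &\le C\iint\Big[\zeta^2\sqrt\m\,S^q|DW|+\zeta S^q|W|\Big]\\
 &\le C\Big(\iint\zeta^2S^q|W|^2\Big)^{\frac12}.
\end{align*}
As $h\downarrow0$ we have $W\to\partial_tv$ in $L^2(Q_{2R}^+)$. It follows that
\[
 \iint\zeta^2\min\{|\partial_tv|,M\}^q|\partial_tv|^2\le C.
\]
Letting $M\to\infty$ completes the proof of \eqref{vt-q}.

We now apply \eqref{vt-q} with $R=1$ and $q=q_1+2$ to $v_{L,1}$. The result is
\[
 \iint_{Q_L^+}|\partial_tv|^{q_1+2}\le CL^{n-q_1},
\]
with $C$ independent of $L$. Since $q_1>n$, the limit $L\to\infty$ gives $\partial_tv=0$.\qed

\subsection{Proof of Theorem~\ref{thm:liou} in the case $p<2$}
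Because of the loss $\theta$ in Lemma~\ref{lem:cacc-q}, we keep $h$ positive. Now $\m\ge c>0$. Integrating the system in time, we obtain
\[
 w=h\Div G,\qquad G(x,t):=\fint_{t-h}^t\A(Dv(x,s))\d s,\qquad|G|\le1.
\]
We test this identity with $\zeta^2|w|^qw$, where $q\in[2,q_1]$. This gives
\[
 \iint\zeta^2|w|^{q+2}\le Ch\iint\Big[\zeta^2|w|^q|Dw|+\zeta|w|^{q+1}\Big].
\]
Young's inequality and Lemma~\ref{lem:cacc-q} lead to
\begin{equation}\label{recursion}
 \iint_{Q_R^+}|w|^{q+2}\le Ch^2\iint_{Q_{2R}^+}\Big[|w|^{q-2}|Dw|^2+|w|^q\Big]\le Ch^2\iint_{Q_{4R}^+}|w|^{q-\theta}.
\end{equation}
Let $d:=2+\theta=4-p$, and note that $d<q_o$. We claim that, for every $R\ge1$,
\begin{equation}\label{frac}
 \iint_{Q_R^+}|w|^{q-\theta}\le Ch^{\frac{2q}d}\qquad\text{for }d\le q\le q_1+d.
\end{equation}
For $q=d$ this follows from Lemma~\ref{lem:vt}. By \eqref{recursion}, the estimate for some $q\le q_1$ implies the one for $q+d$. In particular it holds for $q=2d$, and by H\"older's inequality for all $q\in[d,2d]$. Finitely many further applications of \eqref{recursion} prove \eqref{frac}.

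Lemma~\ref{lem:cacc-q} and \eqref{frac} yield
\[
 \iint_{Q_1^+}|w|^{q_1-2}|Dw|^2\le Ch^{\frac{2q_1}d}.
\]
We fix $h$ and apply this inequality to $v_{L,1}$ with the step $hL^{-2}$. After scaling back we find
\[
 \iint_{Q_L^+}|w|^{q_1-2}|Dw|^2\le CL^{n+q_1-\frac{4q_1}d}=CL^{n-\frac{pq_1}{4-p}}.
\]
The exponent is negative because $q_1>q_o$. Hence $|w|^{q_1/2}$ does not depend on $x$. It vanishes on the boundary, so $w=0$ for every $h\in(0,1]$.\qed

\section{A priori estimates for the model problem}\label{sec:model}
In this section $p>\frac{2n}{n+2}$ satisfies \eqref{E} and \eqref{P}. Our goal is the following estimate.

\begin{proposition}\label{prop:model}
There is $\alpha_1=\alpha_1(n,N,p)>0$ with the following property. Let $H\subset\R^n$ be an open half-space with $0\in\overline H$, and put $\mathcal D_r:=Q_r\cap(H\times\R)$. Let $v$ solve \eqref{hom} in $\mathcal D_1$, with $\iint_{\mathcal D_1}|Dv|^p\le M$. Assume that on $Q_1\cap(\partial H\times\R)$ it coincides with an affine function of $x$ whose slope is at most $M$. Then
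\[
 \|Dv\|_{C^{0,\alpha_1}(\mathcal D_{1/2})}\le C(n,N,p,M).
\]
\end{proposition}

By a \emph{model solution} we mean a weak solution of \eqref{hom} in $Q_1^+$ with $v=Ax$ on $\{x_n=0\}$. A matrix $B$ is \emph{compatible} with $v$ if $Bx=Ax$ on $\{x_n=0\}$. In that case $|B|\ge|A|$. We abbreviate $P:=\max\{2,p\}$.

\subsection{Compactness}
\begin{lemma}\label{lem:compact}
Model solutions with $|A|+\mu+\iint_{Q_1^+}|Dv|^p\le M$ satisfy
\[
 S(r):=\sup_{-r^2<t<0}\int_{B_r^+}|v-Ax|^2\d x\le C(r,M)\qquad\text{for }r<1.
\]
Every sequence of such solutions has a subsequence along which $A$ and $\mu$ converge, and $v$ and $Dv$ converge in $L^p(Q_r^+)$ for all $r<1$. The limit solves \eqref{hom} with the limiting parameter and boundary values.
\end{lemma}

\begin{proof}
Let $w=v-Ax$. By Poincar\'e's inequality, $w$ is bounded in $L^p(Q_1^+)$. The standard energy estimate therefore gives
\[
 S(r)\le\frac C{(s-r)^P}\Big[1+\iint_{Q_s^+}|w|^2\Big]\qquad\text{for }\tfrac12\le r<s<1.
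\]
This suffices if $p\ge2$. If $p<2$, the embedding $W^{1,p}\subset L^2$ shows that $\iint_{Q_s^+}|w|^2\le CS(s)^{1-\frac p2}$. Young's inequality and the usual iteration over radii then bound $S(r)$.

By the parabolic Sobolev inequality, $w$ is bounded in $L^{p(n+2)/n}(Q_r^+)$, and this exponent exceeds $P$. The system bounds $\partial_tw$ in a negative Sobolev space. Hence a subsequence $(w_j)$ converges in $L^P(Q_r^+)$ for all $r<1$; see \cite{Si}. We test the difference of the systems for $v_i$ and $v_j$ with a cut-off of $w_i-w_j$. Monotonicity then shows that $(Dv_j)$ is a Cauchy sequence in $L^p(Q_r^+)$.
\end{proof}

\subsection{The non-degenerate regime}
We say that a model solution is \emph{regular with constant $C$} if there is a matrix $B_*$ such that
\begin{equation}\label{regular}
 |B_*|\le C\qquad\text{and}\qquad\fint_{Q_r^+}|Dv-B_*|^p\le Cr^{\frac12}\quad\text{for all }r\in(0,1].
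\end{equation}

\begin{lemma}\label{lem:eps}
For $0<m\le M$ there are $\eps_o(m,M)>0$ and $C(m,M)$ with the following property. If $B$ is compatible with a model solution $v$, and
\[
 m\le\mu+|B|\le M,\qquad\fint_{Q_1^+}|Dv-B|^p\le\eps_o,
\]
then $v$ is regular with constant $C$.
\end{lemma}

\begin{proof}
Let $\psi(s):=(1+s)^{p-2}s^2$ and $\Phi(r,B):=\fint_{Q_r^+}\psi(|Dv-B|)$. For $\frac m2\le\mu+|B|\le2M$, it follows from \eqref{def:m} that
\[
 \big(\A(B+\xi)-\A(B)\big)\cdot\xi\approx|\A(B+\xi)-\A(B)||\xi|\approx\psi(|\xi|).
\]
By Taylor's formula for small $\xi$ and the growth of $\A$ otherwise,
\begin{equation}\label{taylor}
 |\A(B+\xi)-\A(B)-D\A(B)\xi|\le C\psi(|\xi|).
\end{equation}
If $B$ is compatible, then $w=v-Bx$ vanishes on the flat boundary. Testing with a cut-off of $w$ gives, for $r\le\frac12$,
\begin{equation}\label{cacc}
 \sup_{-r^2<t<0}\fint_{B_r^+}\Big|\frac wr\Big|^2\d x+\Phi(r,B)\le C\fint_{Q_{2r}^+}\Big[\Big|\frac wr\Big|^2+\Big|\frac wr\Big|^P\Big].
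\end{equation}
We claim that there are $\tau\in(0,\frac1{16})$ and $C_*$ such that, whenever $\Phi(1,B)$ is small enough, some compatible $B'$ satisfies
\begin{equation}\label{decay}
 |B'-B|^2\le C_*\Phi(1,B),\qquad\Phi(\tau,B')\le\tau\,\Phi(1,B).
\end{equation}

To prove this, consider any sequence $v_j,B_j,\mu_j$ with $0<\eps_j^2:=\Phi_j(1,B_j)\to0$, and let $w_j=v_j-B_jx$. We first note that
\begin{equation}\label{wj}
 \iint_{Q_{1/2}^+}\big[|w_j|^2+|w_j|^P\big]\le C\eps_j^2.
\end{equation}
For $p\ge2$ this is Poincar\'e's inequality. For $p<2$ let $y_j(t)=\int_{B_1^+}\psi(|Dw_j|)\d x$. Sobolev's inequality bounds $\int_{B_{1/2}^+}|w_j|^2\d x$ by $C(y_j+y_j^{2/p})$, and Lemma~\ref{lem:compact} bounds it by $C$. It is therefore at most $Cy_j$, and \eqref{wj} follows.

By \eqref{cacc}, the maps $W_j=w_j/\eps_j$ are bounded in $L^\infty(L^2)$ on $Q_{1/4}^+$. Their gradients are bounded in $L^{\min\{p,2\}}$. Since $p>\frac{2n}{n+2}$, the $W_j$ are bounded in $L^s(Q_{1/4}^+)$ for some $s>2$. By \eqref{taylor},
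\[
 \partial_tW_j-\Div\big(D\A(B_j)DW_j\big)=\Div R_j,\qquad\|R_j\|_{L^1}\le C\eps_j.
\]
Hence a subsequence converges in $L^2(Q_{1/4}^+)$ to a map $W$; see again \cite{Si}. On $\{|Dw_j|\le1\}$ the gradients $DW_j$ are bounded in $L^2$, and on the complement their $L^1$-norm is at most $C\eps_j$. Thus $DW\in L^2$.

The limit $W$ solves a uniformly parabolic linear system with constant coefficients and vanishes on $\{x_n=0\}$. It is therefore smooth up to the flat boundary. So there is $\xi\in\R^N$ with $|\xi|\le C$ and $|W-\xi x_n|\le C\tau^2$ on $Q_{2\tau}^+$.

If $p>2$, the parabolic Sobolev inequality also gives $\iint_{Q_{1/4}^+}|w_j|^{p(n+2)/n}\le C\eps_j^{2+2p/n}$. Interpolation with \eqref{wj} yields $\iint_{Q_{1/4}^+}|w_j|^p=o(\eps_j^2)$. In either case, \eqref{cacc} with $B_j'=B_j+\eps_j\xi\otimes e_n$ implies
\[
 \limsup_{j\to\infty}\eps_j^{-2}\Phi_j(\tau,B_j')\le C\tau^2.
\]
The constant is independent of $\tau$ and of the sequence. We fix $\tau$ with $C\tau<1$, and \eqref{decay} follows by contradiction.

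For small $\eps_o$ the excess $\Phi(1,B)$ is as small as we wish. We iterate \eqref{decay} with the solutions $v_{\tau^i,1}$. The resulting matrices stay in the range $\frac m2\le\mu+|B|\le2M$ and converge geometrically to some $B_*$, and $\Phi(r,B_*)\le Cr$. Since $\fint_{Q_r^+}|Dv-B_*|^p\le C(\Phi+\Phi^{p/2})(r,B_*)$, we obtain \eqref{regular}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:model}}
We call a model solution \emph{normalized} if $|A|+\mu\le1$ and $\fint_{Q_1^+}|Dv|^p\le1$. In Steps 1 to 4, all constants depend only on $n,N,p$.

\medskip\noindent\emph{Step 1: An alternative for small boundary slopes.}
There are $\delta,\kappa\in(0,\frac12)$ and $C$ such that every normalized solution with $|A|+\mu\le\delta$ satisfies one of the following:
\begin{enumerate}
 \item[(i)] both $v_{\kappa,1}$ and $v_{\kappa,1/2}$ are normalized;
 \item[(ii)] $v$ is regular with constant $C$.
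\end{enumerate}
Indeed, suppose first that $A=0$ and $\mu=0$. Then the odd extension of $v$ solves \eqref{hom} in $Q_1$, and Theorem~\ref{thm:int} applies. The matrix $B=Dv(0,0)$ is compatible and satisfies $|B|\le C_o$. We fix $\kappa$ so small that $Q_\kappa\cup Q_{\kappa,1/2}\subset Q_{1/2}$, and that on this union
\[
 |Dv-B|\le\min\Big\{\tfrac18,\tfrac12\eps_o\big(\tfrac14,C_o+1\big)^{\frac1p}\Big\}.
\]
If $|B|\le\frac14$, then (i) holds with strict inequalities. Otherwise Lemma~\ref{lem:eps} applies to $v_{\kappa,1}$, again with a strict inequality for the excess, and (ii) holds. By Lemma~\ref{lem:compact}, these inequalities persist for sufficiently small $|A|+\mu$, with $A+B$ in place of $B$.

\medskip\noindent\emph{Step 2: The gradient bound.}
Every normalized solution satisfies
\begin{equation}\label{lip}
 \sup_{Q_{1/2}^+}|Dv|\le C_1.
\end{equation}
To see this, assume first that $|A|+\mu\le\delta$. The rescaling $v\mapsto v_{\kappa,1}$ changes neither $A$ nor $\mu$. We repeat it as long as (i) holds. Whether or not (ii) eventually occurs, we obtain $\fint_{Q_r^+}|Dv|^p\le C$ for all $r\le1$.

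For a general normalized solution we use \eqref{start} with a large $\lambda\ge1/\delta$. This reduces the problem to the previous case at every point $z$ of the flat boundary of $Q_{1/2}^+$. Hence $\fint_{Q_r^+(z)}|Dv|^p\le C$ for $r\le\frac12$. At points $(x,t)\in Q_{1/2}^+$ with $x_n\le\frac14$, we now apply the rescaled Theorem~\ref{thm:int} on $Q_{x_n}(x,t)$. At the remaining points it applies directly. This proves \eqref{lip}.

\medskip\noindent\emph{Step 3: Boundary slopes that are not small.}
Every normalized solution with $|A|+\mu\ge\delta$ is regular with a uniform constant.

Suppose, to the contrary, that such solutions $v_j$ fail to be regular with constant $j$. By Lemma~\ref{lem:compact} we may assume that they converge to a solution $v$ with parameters $A$ and $\mu$. By \eqref{lip} and the same lemma, a sequence of blow-ups $v_{r,1}$ with $r\downarrow0$ converges to a solution in $\R^n_+\times(-\infty,0)$. The gradients converge locally in $L^p$, and the limit has gradient bounded by $C_1$ and boundary values $Ax$.

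By Theorem~\ref{thm:liou}, this limit is a linear map $Bx$, where $B$ is compatible with $v$ and $|B|\le C_1$. Thus for some $r\in(0,\frac12)$,
\[
 \fint_{Q_r^+}|Dv-B|^p<\eps_o(\delta,C_1+2).
\]
For large $j$ the same inequality holds for $v_j$ and the compatible matrix $B+A_j-A$. We apply Lemma~\ref{lem:eps} to $(v_j)_{r,1}$. It follows that $v_j$ is regular with a constant independent of $j$, a contradiction.

\medskip\noindent\emph{Step 4: Decay at a boundary point.}
There is $\alpha>0$ such that every normalized solution satisfies
\begin{equation}\label{camp}
 \inf_B\fint_{Q_r^+}|Dv-B|^p\le Cr^\alpha\qquad\text{for }r\le1.
\end{equation}
Consider $v^{(i)}:=v_{\kappa^i,2^{-i}}$ for $i\ge0$. By Steps 1 and 3, if $v^{(i)}$ is normalized, then either it is regular with a uniform constant or $v^{(i+1)}$ is normalized. Let $I\le\infty$ be the first index for which the former case occurs.

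With $\vartheta:=2^{-p}\kappa$ we have $Q_{s\vartheta^i}\subset Q_{s\kappa^i,2^{-i}}$ for $s>0$, and the ratio of the two volumes is at most $C^i$. By \eqref{lip},
\begin{equation}\label{small}
 |Dv|\le C_12^{-i}\quad\text{on }Q^+_{\vartheta^i/2}\qquad\text{for }i\le I.
\end{equation}
If $I<\infty$, the regularity of $v^{(I)}$ gives, with a uniform constant $C_2$,
\[
 \inf_B\fint_{Q_r^+}|Dv-B|^p\le C_2^{I+1}r^{\frac12}\qquad\text{for }r\le\vartheta^I.
\]
Choose $\ell\ge2$ with $C_2\vartheta^{\ell/4}\le1$. For $r\le\vartheta^{\ell I}$ the last bound is at most $C_2r^{1/4}$. Any other radius satisfies $\vartheta^{\ell(i+1)}<r\le\vartheta^{\ell i}$ for some $i<I$. For $i\ge1$ we use \eqref{small} and $B=0$, and for $i=0$ we use the normalization. This proves \eqref{camp}.

\medskip\noindent\emph{Step 5: Conclusion.}
Let $v$ be as in the proposition. At each point of $Q_{7/8}\cap(\partial H\times\R)$ we obtain a normalized solution by a rigid motion, the subtraction of a constant, and \eqref{start}. Together with Theorem~\ref{thm:int}, Step 2 gives $|Dv|\le C(M)$ on $\mathcal D_{3/4}$. Moreover, \eqref{camp} holds at these boundary points for small $r$, with a constant $C(M)$.

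Let $z=(x,t)\in\mathcal D_{5/8}$, let $r$ be small, and fix $s\in(0,1)$ with $s\alpha>(1-s)(n+2)$. If $\operatorname{dist}(x,\partial H)\ge r^s$, Theorem~\ref{thm:int} bounds the oscillation of $Dv$ on $Q_r(z)$ by $Cr^{(1-s)\alpha_o}$. Otherwise $Q_r(z)$ lies in a cylinder of radius $2r^s$ centered on the boundary, and \eqref{camp} gives
\[
 \inf_B\fint_{Q_r(z)\cap\mathcal D_1}|Dv-B|^p\le Cr^{s\alpha-(1-s)(n+2)}.
\]
Campanato's characterization of H\"older continuity completes the proof.\qed

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:ell}}\label{sec:proof}
We may assume that $\beta\le1-\frac{n+2}\sigma$. Near a boundary point we write $\partial\Omega$ as a graph $x_n=\phi(x')$ and flatten it by the volume-preserving map $x\mapsto(x',x_n-\phi(x'))$. We keep the names $u,g,b$. The system becomes
\begin{equation}\label{flat}
 \partial_tu-\Div\mathcal A(x,Du)=b,\qquad\mathcal A(x,\xi):=\A\big(\xi\Psi(x)\big)\Psi(x)^t,
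\end{equation}
where the matrix field $\Psi$ and its inverse are of class $C^{0,\beta}$. Furthermore, $u=g$ on $\{x_n=0\}$, and the assumptions on $g$ and $b$ are preserved.

It suffices to prove a uniform Campanato estimate at the points $z_1=(x_1,t_1)$ of such a chart that lie in the closed upper half-space. Away from the boundary, the same argument applies with $\Psi=I$ and full cylinders. A covering argument then gives the theorem. Constants may now depend on the quantities listed in Theorem~\ref{thm:main}.

\subsection{A comparison estimate}
Let $\lambda\ge1+\|Dg\|_{L^\infty}$, and suppose that $Q_{r,\lambda}(z_1)$ lies in the chart and satisfies
\begin{equation}\label{intrinsic}
 \fint_{Q_{r,\lambda}^+(z_1)}|Du|^p\le\lambda^p.
\end{equation}
We translate $z_1$ to the origin and put $\tilde u=u_{r,\lambda}$ and $\tilde g=g_{r,\lambda}$. These maps are defined on a set $\mathcal D_1$ as in Proposition~\ref{prop:model}.

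\begin{lemma}\label{lem:comp}
There are $r_*>0$ and $C_3\ge1$, independent of $\lambda$, such that for $r\le r_*$ some map $v$ satisfies
\[
 \iint_{\mathcal D_1}|D\tilde u-Dv|^p\le C_3r^{\frac\beta2},\qquad\|Dv\|_{C^{0,\alpha_1}(\mathcal D_{1/2})}\le C_3.
\]
\end{lemma}

\begin{proof}
Let $\tilde{\mathcal A}$ and $\tilde b$ denote the rescaled vector field and right-hand side. We have
\[
 \|\tilde b-\partial_t\tilde g\|_{L^\sigma(\mathcal D_1)}\le r^{1-\frac{n+2}\sigma}\lambda^{1-p+\frac{p-2}\sigma}\|b-\partial_tg\|_{L^\sigma}\le Cr^\beta,
\]
because the exponent of $\lambda$ is negative. Similarly,
\[
 |D\tilde g-D\tilde g(0)|\le C\lambda^{-1}r^\beta\max\big\{1,\lambda^{\frac{2-p}2}\big\}^\beta\le Cr^\beta
\]
and
\[
 |\tilde{\mathcal A}(x,\xi)-\tilde{\mathcal A}(0,\xi)|\le Cr^\beta(1+|\xi|)^{p-1}.
\]
Let $v$ solve $\partial_tv=\Div\tilde{\mathcal A}(0,Dv)$ in $\mathcal D_1$, with the values $\tilde u-\tilde g+D\tilde g(0)x$ on the parabolic boundary. The time derivative of this datum lies in $L^{p'}(W^{-1,p'})+L^2$, so $v$ exists by the theory of monotone operators.

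The map $w=\tilde u-\tilde g+D\tilde g(0)x-v$ vanishes on the parabolic boundary and satisfies
\[
 \partial_tw-\Div\big[\tilde{\mathcal A}(x,D\tilde u)-\tilde{\mathcal A}(0,Dv)\big]=\tilde b-\partial_t\tilde g.
\]
We test with $w$ and use \eqref{intrinsic} and the three bounds above. After absorbing the contribution of the right-hand side, we obtain
\begin{align*}
 \sup_t\int|w|^2\d x&+\iint_{\mathcal D_1}\big[\tilde{\mathcal A}(0,D\tilde u)-\tilde{\mathcal A}(0,Dv)\big]\cdot(D\tilde u-Dv)\\
 &\le Cr^\beta\Big[1+\iint_{\mathcal D_1}|Dv|^p\Big].
\end{align*}
For small $r$, coercivity gives $\iint_{\mathcal D_1}|Dv|^p\le C$. By \eqref{def:m}, and H\"older's inequality if $p<2$, we then get
\[
 \iint_{\mathcal D_1}|D\tilde u-Dv|^p\le Cr^{\beta\min\{1,\frac p2\}}.
\]
This is the first assertion.

On the flat boundary, $v$ equals the time-independent function $D\tilde g(0)x$, whose slope is at most $1$. A linear change of the space variables turns the frozen system into \eqref{hom}. Proposition~\ref{prop:model} and a covering argument give the second assertion.
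\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We first show that mean values of $|Du|^p$ grow more slowly than any negative power of the radius. Let $L:=2C_3$ and $\eps>0$. Choose $\kappa\in(0,\frac12)$ so small that $Q_{\kappa,L}\subset Q_{1/2}$ and $L\le\kappa^{-\eps}$. If \eqref{intrinsic} holds and $r\le r_*$, then Lemma~\ref{lem:comp} gives
\[
 \Big(\fint_{Q_{\kappa,L}\cap\mathcal D_1}|D\tilde u|^p\Big)^{\frac1p}\le C_3+C(\kappa,L)r^{\frac\beta{2p}}\le L,
\]
after decreasing $r_*$ in dependence on $\kappa$. In other words, \eqref{intrinsic} passes from $(r,\lambda)$ to $(\kappa r,L\lambda)$.

By \eqref{start} there is an initial pair $(r_o,\lambda_o)$ with $r_o\le r_*$, independent of $z_1$. Hence \eqref{intrinsic} holds for all the pairs
\[
 r_i=\kappa^ir_o,\qquad\lambda_i=L^i\lambda_o\le C_\eps r_i^{-\eps},\qquad i\ge0.
\]

Now let $(r,\lambda)$ be one of these pairs, and let $\rho\le\frac12\lambda^{-p}r$. In the rescaled variables, $Q_\rho(z_1)$ becomes a cylinder of volume $c\lambda^{p-2}(\rho/r)^{n+2}$ that is contained in $Q_{\lambda^p\rho/r}$. Lemma~\ref{lem:comp} therefore yields, with an exponent $a=a(p)$,
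\begin{equation}\label{final}
 \inf_B\fint_{Q_\rho^+(z_1)}|Du-B|^p\le C\lambda^a\Big[\Big(\frac\rho r\Big)^{\alpha_1p}+\Big(\frac r\rho\Big)^{n+2}r^{\frac\beta2}\Big].
\end{equation}
Define $s\in(0,1)$ by $(1-s)(n+2)=\frac{s\beta}4$, and let
\[
 \omega:=\min\Big\{(1-s)\alpha_1p,\frac{s\beta}4\Big\}.
\]
We fix $\eps$ so small that $\eps p<1-s$ and $\eps a\le\frac\omega2$. For small $\rho$ we choose $i$ with $\kappa\rho^s<r_i\le\rho^s$. Then $\lambda_i\le C\rho^{-\eps}$, so \eqref{final} is applicable, and its right-hand side is at most $C\rho^{\omega/2}$.

By Campanato's characterization, $Du$ is H\"older continuous up to the boundary with exponent $\frac\omega{2p}$. This exponent depends only on $n,N,p,\beta$ and $\sigma$, and all constants have the asserted dependencies.\qed

\subsection{Proof of Theorem~\ref{thm:ell}}
For time-independent solutions, the conclusion of Proposition~\ref{prop:model} holds for every $p>1$ that satisfies \eqref{E}. If $p\le n+2$, this follows from Proposition~\ref{prop:stat} and its interior version, which has the same proof without the reflection. In the remaining case, $n=2$ and $p>4$, condition \eqref{P} holds and Proposition~\ref{prop:model} applies directly.

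We now repeat the two preceding subsections with balls in place of cylinders, assuming $\beta\le1-\frac n\sigma$. There are only two changes. First, in Lemma~\ref{lem:comp} the right-hand side is estimated by Sobolev's inequality:
\[
 \int|\tilde b\cdot w|\le C\|\tilde b\|_{L^n}\|Dw\|_{L^1}\le Cr^\beta\|Dw\|_{L^p}.
\]
Second, the initial pair $(r_o,\lambda_o)$ exists for every $p>1$, since the balls do not depend on $\lambda$. The iteration and the Campanato estimate are unchanged.\qed

\end{document}
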